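# A counterexample to Baker's conjecture, and the sharp growth condition for bounded Fatou components

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker's conjecture, from 1981, states that a transcendental entire function of order less than 1/2 has no unbounded Fatou components. We disprove it. For every $\rho\in[0,1]$ we construct an entire function of order $\rho$ with an orbit of unbounded wandering domains, which can be chosen escaping or oscillating. The oscillating examples also disprove the conjecture of Nicks, Rippon and Stallard that the escaping set of a function of order less than 1/2 is a spider's web. Together with a theorem of Rippon and Stallard, the construction gives the exact growth threshold for both statements.

## 1. Introduction

Let $f$ be a transcendental entire function with maximum modulus $M(r)$, Julia set $J(f)$ and escaping set $I(f)$. Its order is $\limsup_{r\to\infty}\log\log M(r)/\log r$. For a Fatou component $U$, let $U_n$ be the component containing $f^n(U)$. A wandering domain is *escaping* if it lies in $I(f)$. It is *oscillating* if its orbits are unbounded but do not tend to infinity.

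A connected set is a *spider's web* if it contains the boundaries of an increasing sequence of bounded simply connected domains whose union is $\mathbb C$.

### Previous results

Baker's conjecture [3] states that all Fatou components of $f$ are bounded if $f$ has order less than $1/2$. It is recorded as open in [5].

Zheng [19] excluded unbounded periodic and preperiodic components, so the problem concerns wandering domains. The conjecture holds for functions of positive lower order (Wang [18]), for real functions with real zeros (Nicks, Rippon and Stallard [11]), and under various conditions of slow or regular growth [1, 3, 9, 14, 17]. The strongest slow-growth result is the following.

**Theorem RS** (Rippon and Stallard [16, Theorem 1.1], with [15]). *Suppose that $M(r)>r$ for $r\ge r_0$. Put $r_{n+1}=M(r_n)$ and*
$$\varepsilon_n=\max_{r_n\le r\le r_{n+1}}\frac{\log\log M(r)}{\log r}.$$
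*If $\sum\varepsilon_n<\infty$, then $I(f)$ is a spider's web and all Fatou components of $f$ are bounded.*

In the other direction, Evdoridou, Glücksam and Pardo-Simón [7] constructed an unbounded wandering domain for each order in $(1/2,1]$. They left open whether a whole orbit of wandering domains can be unbounded when the order is less than $1$.

Nicks, Rippon and Stallard [12, §3] conjectured that $I(f)$ is a spider's web whenever the order is less than $1/2$; see also [6, 13].

### New results

**Theorem A.** *For every $\rho\in[0,1]$ there is a transcendental entire function of order $\rho$ with a wandering domain $U$ such that every $U_n$, $n\ge0$, is unbounded. One can choose $U$ to be escaping, or to be oscillating. In the second case $I(f)$ contains no spider's web.*

Thus both conjectures fail, even at order zero. We also determine which growth condition should replace Baker's. Put $T_0=1$ and $T_{j+1}=\exp T_j$.

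**Theorem B.** *Let $\varepsilon(r)$ be defined and non-increasing for large $r$, with $\varepsilon(r)\ge1/\log\log r$. Let $\mathcal G_\varepsilon$ be the class of transcendental entire functions satisfying $\log M(r)\le r^{\varepsilon(r)}$ for all large $r$. The following are equivalent.*

1. $\sum_j\varepsilon(T_j)<\infty$.
2. *Every Fatou component of every $f\in\mathcal G_\varepsilon$ is bounded.*
3. *$I(f)$ is a spider's web for every $f\in\mathcal G_\varepsilon$.*

For example, write $\log^*r=j$ for $T_j\le r<T_{j+1}$. Then $\varepsilon(r)=(\log^*r)^{-\alpha}$ forces bounded Fatou components if and only if $\alpha>1$.

That (1) implies (2) and (3) follows quickly from Theorem RS. The converses are new. They and Theorem A follow from the next statement.

**Theorem C.** *Let $\omega:[e,\infty)\to(0,2]$ be non-increasing, with $\omega(x)\ge1/\log x$ and $\sum_{j\ge1}\omega(T_j)=\infty$. There is a transcendental entire function of order $\frac12\lim_{x\to\infty}\omega(x)$ that satisfies*
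$$\log\log M(e^x)\le\omega(x)\,x\qquad\text{for all large }x,$$
*and has a wandering domain $U$ with every $U_n$ unbounded. One can choose $U$ to be escaping, or to be oscillating.*

### Outline

Write $z=e^w$ and $w=x+iy$. We construct thin horizontal channels $Q_n$, joining a small disc $D_n$ at $x=a_n$ to a rectangle $V_n$ at $x=b_n$. The discs and rectangles lie in the Fatou set. Along the channels, $f$ acts roughly as $x\mapsto H(x)$ for a convex function $H$.

The function $H$ is nearly linear apart from short bursts of exponential growth. The $n$th burst allows $f$ to be nearly constant on $V_n$, which holds back the outer end of the channel. The inner end eventually catches up, however long the channel was at first. It follows that the Julia set cannot cut across the channel. We then begin again with a much longer channel, and this forces the Fatou components to be unbounded.

Accumulating small delays in this way is an idea of Rippon and Stallard [16, §3], who used it to keep the negative real axis out of the fast escaping set. To obtain a Fatou component, we place the channels on different rays, so that arbitrarily many of them can cross the same circle. We prescribe $f$ on all these rays at once, using almost analytic extensions and Hörmander's $\bar\partial$-estimate. That estimate was first used to construct wandering domains in [7].

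### Conventions

Fix an even smooth function $\beta$, non-increasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $(-1,1)$. For a closed interval $I$, let $\chi_I(x)=\beta(\operatorname{dist}(x,I))$. This is a smooth cutoff function.

Let $\eta_0(y)=\beta(y)(1-y^2)$. Fix $L\ge1$ so large that $L^2(1-\eta_0)-\eta_0''\ge2$ on $\mathbb R$. Put $\kappa=L^{-2}$ and $\eta=(1+\kappa)\eta_0$. Then, for some $y_0\in(0,\frac12)$,
$$L^2(1-\eta)-\eta''\ge1\ \text{ on }\mathbb R,\qquad \eta\ge1+\kappa/2\ \text{ on }[-y_0,y_0].\tag{1}$$

Positive constants $c,C$, and those in $O(\cdot)$, depend only on $\beta$ and $L$. Finally, $X$ is a sufficiently large constant. We use without comment finitely many inequalities, such as $C\log x\le x^{1/10}$, that hold for $x\ge X$.

## 2. The radial profile

A *burst* is a function
$$\lambda^2e^{\lambda(x-s)}\chi_{[s,t]}(x),\qquad 2X\le s<t,\quad 1\le\lambda\le\sqrt{\log s}.$$
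Let $q$ be a locally finite, possibly empty, sum of bursts with disjoint supports. Its *profile* is the solution of
$$H''=\chi_{[2,\infty)}(x)\,\bigl(x^{-3}H+x^{200}\bigr)+q,\qquad H=0\text{ on }(-\infty,1].\tag{2}$$
The profile is smooth, non-negative and convex, so $H(x)/x$ is non-decreasing for $x>0$. Its values on $(-\infty,x]$ depend only on the values of $q$ there.

**Lemma 1.**

(a) *For $1\le x_0\le x$,*
$$H'(x)\le e^{1/x_0}\Bigl(H'(x_0)+x^{201}+\int_{x_0}^xq\Bigr).$$

(b) *On the support of each burst, $e^{\lambda(x-s)}\le\sqrt x\,H(x)$.*

(c) *For $x\ge X$,*
$$H\ge cx^{202}\ge x^{201},\qquad H/x\le H'\le xH,\qquad H''\le x^2H,\qquad |H^{(j)}|\le C_jx^jH.$$

*Proof.* The lower bounds for $H$ and $H'$ follow from (2) and convexity. Since $H\le xH'$, we have $H''\le x^{-2}H'+x^{200}+q$ for $x\ge1$. Gronwall's inequality gives (a).

For (b), note that $e^{2\lambda}\le\sqrt x$. This settles the case $x\le s+2$. For $s+2\le x\le t+1$, use
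$$H(x)\ge\int_{x-2}^{x-1}(x-\xi)q(\xi)\,d\xi\ge e^{\lambda(x-s-2)}.$$

By (b) and (2), $H''\le x^2H$ for $x\ge X$. Hence $p=H'/H$ satisfies $p'\le x^2-p^2$. By (a) with $x_0=1$ we have $p(X)\le e$, so $p(x)\le x$ for all $x\ge X$. Finally, (b) gives $|q^{(j)}|\le C_jx^{j+2}H$, and the remaining bounds follow by differentiating (2). ∎

In particular, $H$ changes by at most a bounded factor on $[x-1/x,x+1/x]$ when $x\ge2X$.

## 3. Choice of the bursts

Fix $\omega$ as in Theorem C. We define numbers $a_n<b_n$, integers $k_n$ and bursts $q_n$ recursively. The indices are grouped into consecutive blocks called *phases*. Let $H_n$ be the profile of $q_0+\dots+q_{n-1}$. The index $0$ starts a phase, and $a_0=4X$.

**Starting a phase.** If $n$ starts a phase and $a_n$ is given, put
$$N_n=\lceil(\log a_n)^{1/3}\rceil,\qquad k_n=4N_n+3,\qquad b_n=H_n^{\circ(2N_n+1)}(a_n),\tag{3}$$
where $\circ$ denotes iteration.

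**Choosing the burst.** Given $a_n,b_n,k_n$, put
$$\lambda_n=Lk_n,\qquad \ell_n=\frac{\omega(b_n^2)\,b_n}{8\lambda_n}.$$
Call $n$ *terminal* if $a_n\ge b_n-2\ell_n$. Put
$$s_n=\begin{cases}b_n-\ell_n,&n\text{ non-terminal},\\ b_n-3\ell_n,&n\text{ terminal},\end{cases}\qquad t_n=s_n+4\ell_n,\qquad h_n=H_n(s_n-3).$$
Let $S_n(x)=e^{\lambda_n(x-s_n)}$ and $q_n=\lambda_n^2S_n\chi_{[s_n,t_n]}$.

**The next index.** If $n$ is terminal, then $n+1$ starts a new phase, with $a_{n+1}=h_n$. Otherwise the phase continues, with
$$k_{n+1}=k_n,\qquad b_{n+1}=h_n,\qquad a_{n+1}=H_n(a_n)-a_n^{-7}H_n'(a_n)(7\log a_n+3).\tag{4}$$

Lemma 1 gives the following facts by induction. For non-terminal $n$,
$$(1-1/a_n)H_n(a_n)\le a_{n+1}\le H_n(a_n)<b_{n+1}.\tag{5}$$
For all $n$,
$$a_{n+1}\ge a_n^{200},\qquad b_{n+1}\ge h_n\ge b_n^{200},\tag{6}$$
$$(\log X)^{1/3}\le k_n\le C(\log a_n)^{1/3},\qquad \frac{b_n}{(\log b_n)^2}\le\ell_n\le\frac{b_n}{4\lambda_n}\le\frac{b_n}{100}.\tag{7}$$

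Thus the $q_n$ are indeed bursts with disjoint supports. From now on, $H$ is the profile of $\sum q_n$. Since $H=H_n$ on $(-\infty,s_n-1]$, we may replace $H_n$ by $H$ in all the formulas above.

We have $\int q_n\le b_n\exp(\frac12\omega(b_n^2)b_n)$, and this bound also exceeds $\sum_{j<n}\int q_j$. Lemma 1(a) and $H\le xH'$ therefore give
$$H(x)\le x^{203}\exp\bigl(\tfrac12\omega(b_n^2)b_n\bigr)\qquad(s_n-1\le x\le s_{n+1}-1).\tag{8}$$
Similarly, $H(x)\le x^{203}$ for $X\le x\le s_0-1$.

**Lemma 2.**

(a) *$h_n\le\exp(b_n^{1/10})$, whereas $H(x)\ge\exp(b_n^{1/2})$ for $x\ge s_n+\ell_n/2$.*

(b) *For $s_n-3\le x\le t_n$,*
$$H(x)\le\Bigl(1+\frac1{b_n}\Bigr)\Bigl[h_n\Bigl(1+C\,\frac{x-s_n+3}{b_n}\Bigr)+S_n(x)\Bigr].$$

(c) *If $n-1$ is non-terminal and $b_{n-1}^2\le x\le x'\le s_n-1$, then*
$$\frac{H(x')}{x'}\le\Bigl(1+\frac C{b_{n-1}}\Bigr)\frac{H(x)}x.$$

*Proof.* (a) The first bound follows from (8) and (6). The second follows from Lemma 1(b) at $s_n+\ell_n/2$, together with (7).

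(b) Put $x_0=s_n-3$. On $[x_0/2,x_0]$ we have $q=0$. Also $h_n\ge\frac12x_0H'(x_0/2)$ and $h_n\ge cx_0^{202}$. Lemma 1(a) thus gives $H'(x_0)\le Ch_n/b_n$. Now
$$H(x)=h_n+H'(x_0)(x-x_0)+\int_{x_0}^x(x-\xi)\bigl(\xi^{-3}H(\xi)+\xi^{200}+q_n(\xi)\bigr)\,d\xi.$$
The three parts of the integral are at most $H(x)/(2b_n)$, $Ch_n(x-x_0)/b_n$ and $S_n(x)$, respectively. Rearranging proves (b).

(c) Put $d=H'(2b_{n-1})$. Since $b_n=h_{n-1}$, part (a) gives $d\ge b_n^{202}$. As $q=0$ on $[2b_{n-1},s_n-1]$, Lemma 1(a) gives
$$H(x')/x'\le H'(x')\le(1+C/b_{n-1})\,d.$$
By convexity, $H(x)\ge d(x-2b_{n-1})\ge dx(1-2/b_{n-1})$. ∎

By Lemma 2(a) and (7), for non-terminal $n$,
$$\ell_{n+1}\ge b_n^{-1/5}\,b_{n+1}.\tag{9}$$

The next lemma is the only place where the divergence of $\sum\omega(T_j)$ is used.

**Lemma 3.** *If $n$ and $n+k_n$ belong to the same phase, then $a_{n+k_n}\ge b_n^2$. Every phase is finite.*

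*Proof.* Consider a phase starting at $p$, and write $k=k_p$. If $n$ and $i$ are non-terminal indices in this phase, then (5) and Lemma 2(a) give
$$a_i\ge b_n-\ell_n/2\quad\Longrightarrow\quad a_{i+1}\ge\tfrac12\exp(b_n^{1/2})\ge b_{n+1}^2.\tag{10}$$
Within the phase, $a_{i+2}\ge a_{i+1}^2\ge H(a_i)$. If $p+k$ belongs to the phase, (3) therefore gives $a_{p+k-1}\ge b_p$, and so $a_{p+k}\ge b_p^2$. The first assertion follows from (10) by induction.

Suppose that the phase is infinite, and put $\gamma_n=\ell_n/b_n=\omega(b_n^2)/(8Lk)$ for $n\ge p$. Lemma 2(a) gives $b_{n+1}^2\le\exp(b_n^2)$. Hence $b_n^2\le T_{n+j_0}$ for some fixed $j_0$, and $\sum\gamma_n=\infty$.

Let $\mathsf P(j)$ be the statement that $a_{n+j}\ge b_n^2$ for all large $n$. Then $\mathsf P(k)$ is true and $\mathsf P(0)$ is false. Choose $j\ge0$ with $\mathsf P(j+1)$ true and $\mathsf P(j)$ false.

If $a_{n+j}\ge s_n-3$ for some $n\ge p$, then (5) and (9) give
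$$a_{n+1+j}\ge(1-2/b_n)\,b_{n+1}\ge b_{n+1}-\ell_{n+1}/2.$$
Repeated use of (10) would then prove $\mathsf P(j)$. Consequently,
$$b_{n-1}^2\le a_{n+j}<s_n-3\qquad\text{for all large }n.$$
By (5) and Lemma 2(c), the ratios $\varrho_n=a_{n+j}/b_n<1$ satisfy
$$\varrho_{n+1}\ge\Bigl(1-\frac1{a_{n+j}}\Bigr)\frac{H(a_{n+j})}{H(s_n-3)}\ge\Bigl(1-\frac C{b_{n-1}}\Bigr)\frac{\varrho_n}{1-\gamma_n}.$$
Since $\sum1/b_n<\infty$ and $\sum\gamma_n=\infty$, this forces $\varrho_n\to\infty$, a contradiction. ∎

There are therefore infinitely many phases, so $\lambda_n\to\infty$ and $\ell_n/b_n\to0$.

In (8), the exponent $\frac12\omega(b_n^2)b_n$ is at most $0.6\,\omega(x)x$ if $x\le b_n^2$, and at most $\sqrt x$ if $x\ge b_n^2$. Since $\omega(x)\ge1/\log x$ and $s_n/b_n\to1$, we obtain from (8) that
$$\log(2H(x))\le\omega(x)x\ \text{ for large }x,\qquad \limsup_{x\to\infty}\frac{\log H(x)}x\le\frac12\lim_{x\to\infty}\omega(x).\tag{11}$$

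## 4. A subharmonic weight

We work on the cylinder $\mathbb C/2\pi i\mathbb Z$, with coordinate $w=x+iy$. An unqualified $H$ means $H(x)$.

Choose $\theta_n\in(-\pi,\pi]$ congruent to $(2n+1)\pi/k_n$ modulo $2\pi$, and put
$$R_n=\{a_n/2\le x\le2b_n,\ |y-\theta_n|\le2/k_n\}.$$
These rectangles are pairwise disjoint. Indeed, if two indices of one phase differ by less than $k_n$, their angles differ by at least $2\pi/k_n$. In all other cases the $x$-ranges are disjoint, by Lemma 3 and (6). Also, $R_n$ has distance at least $1/k_n$ from the line $y=0$.

For every $n$, define the *valley*
$$Y_n(w)=-\chi_{[s_n+1,t_n-1]}(x)\,S_n(x)\,\eta\bigl(k_n(y-\theta_n)\bigr),$$
and put
$$\zeta_n=w-a_n-i\theta_n,\qquad\sigma_n=a_n^{-7},\qquad\tau_n=\sigma_n/100.$$
For non-terminal $n$, put $m_n=\sigma_nH'(a_n)$ and define the *well*
$$W_n(w)=\tfrac12m_n\,\beta(a_n|\zeta_n|)\log\bigl(|\zeta_n|^2+\tau_n^2\bigr).$$
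For terminal $n$, put $W_n=0$. By Lemma 1 and (4), for non-terminal $n$,
$$a_n^{-8}H(a_n)\le m_n\le a_n^{-6}H(a_n),\qquad a_{n+1}=H(a_n)+m_n\log\sigma_n-3m_n.\tag{12}$$

The functions $Y_n$ and $W_n$ are smooth and non-positive, with disjoint supports in $R_n$. Define
$$u=H+\sum_n(Y_n+W_n).$$
Then $u\le H$, with equality for $x\le3X$. On $R_n$, the function $u$ is even in $y-\theta_n$.

**Lemma 4.** *For $x\ge X$,*
$$\Delta u\ge\frac H{2x^3},\qquad |\partial^\alpha u|\le C_\alpha x^{7|\alpha|}H\quad(|\alpha|\ge1).$$

*Proof.* We drop the index $n$. The derivative bounds follow from Lemma 1(b),(c) and (12), since derivatives of $\log(|\zeta|^2+\tau^2)$ of order $j\ge1$ are bounded by $C_j\tau^{-j}$.

On the support of a valley, with $\chi=\chi_{[s+1,t-1]}$, (1) gives
$$q+\Delta Y=S\Bigl[\lambda^2(1-\chi)+\chi k^2\bigl(L^2(1-\eta)-\eta''\bigr)-(2\lambda\chi'+\chi'')\eta\Bigr]\ge S(k^2-Ck)\ge0.$$
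A well is subharmonic for $|\zeta|<1/(2a)$. On the rest of its support,
$$|\Delta W|\le Cma^2\log a\le Ca^{-4}(\log a)H(a)\le H/(2x^3).$$
The bound for $\Delta u$ now follows from $H''\ge x^{-3}H+q$. ∎

Define the *traps*
$$D_n=\{|\zeta_n|<\tau_n\},\qquad V_n=\{s_n+\ell_n/2<x<t_n-\ell_n/2,\ |y-\theta_n|<y_0/k_n\}.$$
The $x$-range of $V_n$ always contains $(b_n-\ell_n/2,b_n+\ell_n/2)$. For terminal $n$ it also contains $[a_n-1,b_n]$, so $D_n\subset V_n$.

**Lemma 5.**

(a) *For every $n$, $u\le-2h_n$ on $V_n$.*

*If $n$ is non-terminal and $g_n(x)=u(x+i\theta_n)$, then also:*

(b) *$u\le a_{n+1}-m_n$ on $D_n$, and $u\ge a_{n+1}+m_n$ for $\sigma_n/2\le|\zeta_n|\le\sigma_n$;*

(c) *$g_n\ge H/2$ and $g_n'\ge H/x$ on $[a_n,s_n]$;*

(d) *$g_n\le b_{n+1}+\ell_{n+1}/4$ on $[a_n,b_n]$.*

*Proof.* (a) On $V_n$, Lemma 2(b) and (1) give $u\le Ch_n-\kappa S_n/4$. Here $S_n\ge\exp(b_n^{1/2})$, while $h_n\le\exp(b_n^{1/10})$.

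(b) By Lemma 1, $H'(a_n+\tau_n)\le2H'(a_n)$. Thus, on $D_n$,
$$u\le H(a_n)+m_n/50+m_n\log(\sqrt2\,\sigma_n/100)\le H(a_n)+m_n\log\sigma_n-4m_n.$$
On the annulus, convexity of $H$ gives $u\ge H(a_n)-m_n+m_n\log(\sigma_n/2)$. Now use (12).

(c) On this interval $Y_n=0$. The well is non-decreasing in $|\zeta_n|$, and $|W_n|\le Cm_n\log a_n\le H/2$.

(d) For $x\le s_n+1$, Lemma 2(b) gives $g_n\le H(s_n+1)\le h_n(1+C/b_n)$. For $s_n+1\le x\le b_n$, it gives
$$g_n(x)\le h_n\bigl(1+C(x-s_n+3)/b_n\bigr)-\kappa S_n(x)/2.$$
The right side is negative when $x\ge s_n+b_n^{1/2}$. Hence $g_n\le h_n(1+Cb_n^{-1/2})$ throughout $[a_n,b_n]$. Now use $h_n=b_{n+1}$ and (9). ∎

## 5. The entire function

We use Hörmander's theorem in the following form [10, Lemma 4.4.1]. Let $\varphi\in C^2(\mathbb C)$ be real with $\Delta\varphi>0$. Let $\mu$ be smooth with $\int|\mu|^2e^{-\varphi}(1+1/\Delta\varphi)\,dA<\infty$. Then $\bar\partial v=\mu$ has a solution satisfying
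$$\int|v|^2e^{-\varphi}\,dA\le8\int\frac{|\mu|^2e^{-\varphi}}{\Delta\varphi}\,dA.$$

**Lemma 6.** *Let $\Phi$ be smooth on the cylinder and zero for $x\le2X$. Suppose that $|\bar\partial\Phi|\le KH^{-6}e^u$ for $x\ge2X$, where $K>0$. Then there is an entire function $f$ with*
$$|f(e^w)-\Phi(w)|\le CKH^{-3}e^u\qquad(x\ge2X).$$

*Proof.* Put $\tilde u=u-5\log(H+5)$. The function $t\mapsto t-5\log(t+5)$ is convex and non-decreasing for $t\ge0$. So $\tilde u$ is a convex function of $x$ for $x\le3X$, and it is constant for $x\le1$. For $x\ge X$, Lemmas 1 and 4 give
$$\Delta\tilde u\ge H/(2x^3)-5x^2\ge1.$$
Hence $\varphi(z)=2\tilde u(\log z)+\log(1+|z|^2)$ is smooth on $\mathbb C$, with $\Delta\varphi>0$.

Regard $\Phi$ as a function of $z$, and solve $\bar\partial v=\bar\partial\Phi$ with this weight. Then $f=\Phi-v$ is entire. In the coordinate $w$, Hörmander's estimate yields
$$\int_{x\ge X}|v|^2e^{-2\tilde u}\,dx\,dy\le C\int|\bar\partial\Phi|^2e^{-2\tilde u}\,dx\,dy\le CK^2\int_{2X}^\infty H^{-2}\,dx\le CK^2.$$
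The same computation verifies the integrability hypothesis.

Let $\operatorname{Re}w\ge2X$, and let $D$ be the disc about $w$ of radius $r=H^{-2}$. On $D$, both $u$ and $\log H$ vary by $O(1)$. The Cauchy–Pompeiu formula gives
$$|v(w)|\le C\Bigl(r^{-1}\|v\|_{L^2(D)}+r\sup_D|\bar\partial v|\Bigr)\le CK\bigl(H^{-3}+H^{-8}\bigr)e^{u(w)}.\qquad∎$$

The next lemma gives an almost holomorphic function that equals $e^u$ on a horizontal segment.

**Lemma 7.** *Let $I\subset[3X,\infty)$ be a closed interval, possibly unbounded. Suppose that $u_y(x+i\theta)=0$ whenever $\operatorname{dist}(x,I)\le1$, and put $g(x)=u(x+i\theta)$. There is a smooth function $E$, supported in $\{\operatorname{dist}(x,I)\le1,\ |y-\theta|\le x^{-25}\}$, such that*
$$|E|\le Ce^u,\qquad|\bar\partial E|\le H^{-6}e^u.$$
*For $x\in I$ and $|y-\theta|\le\frac12x^{-25}$,*
$$E=\exp\Bigl(g(x)+i(y-\theta)g'(x)+O\bigl((y-\theta)^2x^{14}H\bigr)\Bigr).\tag{13}$$

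*Proof.* Translate so that $\theta=0$. For a smooth function $\phi(x)$, put
$$\widehat\phi(x+iy)=\sum_{j=0}^{16}\phi^{(j)}(x)\frac{(iy)^j}{j!},\qquad\text{so that}\qquad\bar\partial\widehat\phi=\phi^{(17)}(x)\frac{(iy)^{16}}{2\cdot16!}.$$
Define $E=\beta(x^{25}y)\,\widehat{\chi_I}\,e^{\widehat g}$. Formula (13) follows from Lemma 4.

On the support of $E$, Taylor's formula in $y$ and Lemma 4 give
$$\operatorname{Re}\widehat g-u=-\tfrac12y^2\Delta u(x)+O(|y|^3x^{21}H)\le-\frac{y^2H}{8x^3}.$$
This proves $|E|\le Ce^u$.

The term of $\bar\partial E$ in which $\beta$ is differentiated vanishes unless $|y|\ge\frac12x^{-25}$. It is therefore at most $Cx^{25}\exp(-x^{-53}H/32)\,e^u$. The other terms are at most
$$C|y|^{16}x^{119}H\exp\Bigl(-\frac{y^2H}{8x^3}\Bigr)e^u\le Cx^{143}H^{-7}e^u.$$
Since $H\ge x^{201}$, the sum is at most $H^{-6}e^u$. ∎

We also need cutoffs around the traps. For every $n$, put
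$$\Pi_n=\chi_{[s_n-1,t_n+1]}(x)\,\beta\bigl(k_n(y-\theta_n)/2\bigr).$$
Where $\nabla\Pi_n\ne0$, we have $x\ge s_n-2$ and
$$u=H(x)\ge h_n+H(x)-H(x-1)\ge h_n+H/x.$$
Hence
$$|\bar\partial\Pi_n|\le e^{-h_n}H^{-6}e^u.\tag{14}$$
For non-terminal $n$, put $B_n=\beta(|\zeta_n|/\sigma_n)$. Lemma 5(b) and (12) give
$$|\bar\partial B_n|\le e^{-a_{n+1}}H^{-6}e^u.$$

For non-terminal $n$, let $E_n$ be given by Lemma 7 with $I=[a_n,b_n]$ and $\theta=\theta_n$. Define
$$\Phi_n=\begin{cases}e^{i\theta_{n+1}}\bigl(e^{a_{n+1}}B_n+E_n+e^{b_{n+1}}\Pi_n\bigr),&n\text{ non-terminal},\\[2pt] e^{i\theta_{n+1}}e^{a_{n+1}}\Pi_n,&n\text{ terminal}.\end{cases}$$
Each $\Phi_n$ is supported in $R_n$, and the coefficient of $\Pi_n$ has modulus $e^{h_n}$ in both cases. So Lemma 6 applies to $\Phi=\sum\Phi_n$ with $K=3$. It gives an entire function $f$ with
$$|f(e^w)-\Phi(w)|\le H^{-2}e^u\qquad(x\ge2X).\tag{15}$$
Since $H\ge a_{n+1}$ on the support of $B_n$ and $H\ge h_n$ on that of $\Pi_n$, we have $|\Phi|\le Ce^H$. Therefore
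$$\log M(e^x)\le2H(x)\qquad(x\ge2X).\tag{16}$$

## 6. Proof of Theorem C: the escaping case

We identify subsets of the cylinder with their images under $\exp$. Let $\frac12D_n$ be the disc concentric with $D_n$ of half the radius.

### The traps lie in the Fatou set

For non-terminal $n$, Lemma 5(b) and (15) give
$$f(e^w)=e^{a_{n+1}+i\theta_{n+1}}\bigl(1+O(e^{-m_n})\bigr)\quad\text{on }D_n,$$
where $m_n\ge a_{n+1}^{1/2}$ by (12). For every $n$, Lemma 5(a) gives
$$f(e^w)=e^{h_n+i\theta_{n+1}}\bigl(1+O(e^{-h_n})\bigr)\quad\text{on }V_n.$$
Consequently,
$$f(D_n)\subset\tfrac12D_{n+1},\qquad f(V_n)\subset V_{n+1}\qquad(n\text{ non-terminal}),\tag{17}$$
$$f(D_n)\subset f(V_n)\subset\tfrac12D_{n+1}\qquad(n\text{ terminal}).\tag{18}$$
The iterates thus tend to infinity uniformly on each trap, and all traps lie in the Fatou set. Also $\log M(e^{a_n})\ge a_n^{200}-1$ for non-terminal $n$, so $f$ is transcendental.

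### The two traps are joined

**Lemma 8.** *For every $n$, the sets $D_n$ and $V_n$ lie in the same Fatou component.*

*Proof.* Put $\delta(x)=H(x)^{-2}$, and define the channel
$$Q_n=\{a_n\le x\le b_n,\ |y-\theta_n|\le\delta(x)\}.$$
Its left side lies in $D_n$, and its right side lies in $V_n$. A *crossing* of $Q_n$ is a continuum in $Q_n\cap J(f)$ that meets both the upper and the lower side.

We use a standard fact of plane topology. If a compact subset of a closed rectangle contains no continuum joining top to bottom, then a path in its complement joins the left side to the right side. It therefore suffices to show that no channel has a crossing.

For terminal $n$ this is clear, since $Q_n\subset V_n$. By Lemma 3, it remains to prove that, for non-terminal $n$, a crossing of $Q_n$ produces a crossing of $Q_{n+1}$.

*Step 1: the map on $Q_n$.* Write
$$g=g_n,\qquad y'=y-\theta_n,\qquad P=e^{a_{n+1}}B_n+e^{b_{n+1}}\Pi_n\ge0.$$
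On $Q_n$ we have $u=g(x)+O(1)$ and $|y'g'|\le Cx^7/H$. By (13) and (15),
$$e^{-i\theta_{n+1}}f(e^w)=P+e^g\bigl(1+iy'g'+O(x^{14}H^{-2})\bigr).$$
The real part is at least $P+e^g/2$. Let $\Psi(w)$ be the principal logarithm of this expression, and put $\nu=e^g/(P+e^g)$. Then
$$\Psi=\log(P+e^g)+\nu\bigl(iy'g'+O(x^{14}H^{-2})\bigr),\qquad\operatorname{Re}\Psi\ge\log(P+e^g/2).\tag{19}$$

At points of $Q_n$ the following hold.

- If $|\zeta_n|\le\sigma_n/2$, then $P=e^{a_{n+1}}$.
- If $x\ge s_n-1$, then $P=e^{b_{n+1}}$.
- At all other points, $g\ge a_{n+1}+1$ by Lemma 5(b),(c). Moreover $P\le e^g$ there, because $g=H\ge b_{n+1}$ on $[s_n-2,s_n-1]$.

With Lemma 5(d), these give
$$a_{n+1}\le\operatorname{Re}\Psi<b_{n+1}+\ell_{n+1}/2\qquad\text{on }Q_n.\tag{20}$$

*Step 2: Julia points on the sides.* Let $w$ be a point of $J(f)$ on the upper side of $Q_n$. Its image cannot lie in a trap.

If $x\ge s_n-1$, then $\operatorname{Re}\Psi\ge b_{n+1}$ and $|\operatorname{Im}\Psi|\le Cx^7/H<y_0/k_{n+1}$. By (20), the image would lie in $V_{n+1}$. Hence $x<s_n-1$.

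If $\nu\le H^{-8}$, then $P>e^g$, so $|\zeta_n|\le\sigma_n/2$. Then (19) gives $\Psi=a_{n+1}+O(H^{-8})$. Since $H\ge a_{n+1}$, the image would lie in $D_{n+1}$. Hence $\nu>H^{-8}$.

Lemma 5(c) now gives $y'g'\ge1/(xH)$ and $g\ge H/2$. By (19),
$$\operatorname{Im}\Psi\ge\frac\nu{2xH}\ge H^{-10},\qquad\operatorname{Re}\Psi\ge H/3.$$
As $\delta(H/3)\le(H/3)^{-402}$, we conclude that
$$\operatorname{Im}\Psi(w)>\delta(\operatorname{Re}\Psi(w)).$$
In the same way, $\operatorname{Im}\Psi<-\delta(\operatorname{Re}\Psi)$ at Julia points of the lower side.

*Step 3: the next crossing.* Let $Z$ be a crossing of $Q_n$. On the continuum $\Psi(Z)$, the continuous function $\xi\mapsto\operatorname{Im}\xi/\delta(\operatorname{Re}\xi)$ takes values above $1$ and below $-1$. Hence some subcontinuum $Z'$ is mapped by this function exactly onto $[-1,1]$.

The set $Z'+i\theta_{n+1}$ lies in $J(f)$. By (20), it also lies in $Q_{n+1}\cup V_{n+1}$. It avoids $V_{n+1}$, so it is a crossing of $Q_{n+1}$. ∎

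### Unboundedness

Let $U$ be the Fatou component containing $D_0$, and suppose that some $U_n$ is bounded. Choose $p>n$ starting a phase, so large that $U_n\subset\{|z|<e^{a_p}\}$.

By (6), $p\le\log\log a_p\le N_p$. So, for some $j\le N_p$, the iterate $f^j$ maps $U_n$ into the Fatou component $\Omega$ containing $D_p$. Since $U_n$ is bounded, this map is proper, and hence onto.

By (16), $\log M(e^x)\le H(H(x))$ for $x\ge2X$. By (3), every $z\in\Omega$ therefore satisfies
$$\log|z|\le H^{\circ2N_p}(a_p)<b_p.$$
But $\Omega\supset V_p$ by Lemma 8, and $V_p$ contains a point of modulus $e^{b_p}$. This contradiction shows that every $U_n$ is unbounded.

### The component wanders

Unbounded Fatou components of transcendental entire functions are simply connected [2]. Suppose that $f^d(U_n)\subset U_n$ for some $n$ and some $d\ge1$, and choose $z_*\notin U_n$. By Koebe's theorem, the hyperbolic density of $U_n$ is at least $1/(2|z-z_*|)$.

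For $z\in D_n$, the Schwarz–Pick lemma then shows that $\log|f^{jd}(z)-z_*|$ grows at most linearly in $j$. This contradicts $f^{jd}(z)\in D_{n+jd}$ and (6). So $U$ is an escaping wandering domain.

### Growth

The required upper bounds follow from (11) and (16).

For the lower bound on the order, let $p$ start a phase. Then $p$ and $p+1$ are non-terminal, and $a_{p+1}+1<t_p<s_{p+1}-2$. At $w=t_p+i\theta_{p+1}$ we therefore have $|\Phi|=e^u=e^{H(t_p)}$. By (15) and Lemma 1(b),
$$\log M(e^{t_p})\ge H(t_p)-1\ge t_p^{-1/2}\exp\bigl(\tfrac12\omega(b_p^2)b_p\bigr)-1.$$
Since $t_p/b_p\to1$, the order is exactly $\frac12\lim\omega$. This proves the escaping case. ∎

## 7. Proof of Theorem C: the oscillating case

We keep $H$, $u$ and the functions $\Phi_n$ for non-terminal $n$. At the end of each phase we now send the trap into a fixed bounded set. From there it travels near the positive real axis to the next disc $D_{n+1}$.

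### A family of functions

Let $E_*$ be given by Lemma 7 with $I=[3X,\infty)$ and $\theta=0$. Its support misses every $R_n$, and $u=H$ there. Put
$$\Phi_*=E_*+\sum_{n\text{ non-terminal}}\Phi_n.$$
By Lemma 6 and (14), there are entire functions $f_*$ and $f_n$, for terminal $n$, such that
$$|f_*(e^w)-\Phi_*|\le CH^{-3}e^u,\qquad|f_n(e^w)-\Pi_n|\le Ce^{-h_n}H^{-3}e^u\qquad(x\ge2X).\tag{21}$$

Put $A=\exp(H(4X)+1)$. Since $b_0\ge H(4X)$, (6) gives
$$\sum_{j\ge n}Ae^{-h_j}\le e^{-h_n/2}.\tag{22}$$
For any constants $c_n$ with $|c_n|\le A$, the series
$$f=f_*+\sum_{n\text{ terminal}}c_nf_n\tag{23}$$
converges uniformly on each large circle, and so defines an entire function. It satisfies (15) with $\Phi=\Phi_*+\sum c_n\Pi_n$. Hence it also satisfies (16) and (17).

Let $F$ be any function of the form (23), and let $\xi\ge4X$. On the disc $|w-\xi|\le10/H'(\xi)$, formulas (13) and (15), with Taylor's formula for $H$, give
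$$F(e^w)=\exp\Bigl(H(\xi)+H'(\xi)(w-\xi)+O\bigl(\xi^{16}/H(\xi)\bigr)\Bigr).$$
So $F(e^w)$ has a holomorphic logarithm $\Psi^F_\xi$ on this disc with
$$|\Psi^F_\xi(w)-H(\xi)-H'(\xi)(w-\xi)|\le1.$$
Rouché's theorem and Cauchy's estimate give two consequences.

(i) Every point within distance $4$ of $H(\xi)$ has a $\Psi_\xi^F$-preimage within distance $6/H'(\xi)$ of $\xi$.

(ii) $|(\Psi^F_\xi)'(w)|\le2H'(\xi)$ for $|w-\xi|\le9/H'(\xi)$.

### Choice of the constants

We choose the $c_n$ in increasing order of $n$. Let $n$ be terminal, and put $a=a_{n+1}=h_n$. Let $F$ be the sum (23) restricted to terminal indices less than $n$.

There are $d\ge1$ and $\xi_0\in[4X,H(4X))$ such that the points $\xi_j=H^{\circ j}(\xi_0)$ satisfy $\xi_d=a$. Since $H(x)\ge x^{201}$, we have $d\le\log\log a$.

Put $w_d=a+i\theta_{n+1}$. Applying (i) backwards, choose $w_{d-1},\dots,w_0$ with
$$|w_j-\xi_j|\le6/H'(\xi_j),\qquad\Psi^F_{\xi_j}(w_j)=w_{j+1}.$$
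Set $c_n=e^{w_0}$. Then $1\le|c_n|\le A$.

Let $f$ be the function (23) after all the constants have been chosen. We claim that, with $n$ and $d$ as above,
$$f^{d+1}(V_n)\subset\tfrac12D_{n+1}.\tag{24}$$

All the cutoffs $\Pi_i$ vanish on the discs about the $\xi_j$. By (21) and (22), it follows that $|\Psi^f_{\xi_j}-\Psi^F_{\xi_j}|\le e^{-a/2}$ on these discs.

For $w\in V_n$, Lemma 5(a) and (15) give $|f(e^w)-c_n|\le e^{-2a}$. Thus $f(e^w)=e^{w_0'}$ with $|w_0'-w_0|\le e^{-a/2}$. Define $w'_{j+1}=\Psi^f_{\xi_j}(w_j')$. For $j<d$ we have $H'(\xi_j)\le\xi_j\xi_{j+1}\le a^2$, so (ii) gives, inductively,
$$|w_j'-w_j|\le(3a^2)^je^{-a/2}\le e^{-a/3}\qquad(0\le j\le d).$$
The induction is valid because $e^{-a/3}<1/H'(\xi_j)$ keeps $w_j'$ in the disc of (ii). Finally $e^{-a/3}<\tau_{n+1}/2$, which proves (24).

### Conclusion

By (17), (24) and the proof of (24), all forward images of the traps omit the unit disc. By Montel's theorem, the traps lie in the Fatou set. The proof of Lemma 8 used only this fact and the estimate (15) on non-terminal rectangles. So Lemma 8 holds for the present $f$. The proofs of transcendence and of the growth statements are also unchanged.

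Let $U$ be the component containing $D_0$, and let $p$ start a phase. The disc $D_0$ is mapped into $D_p$ after at least $p$ and at most
$$p\,(1+\log\log a_p)\le N_p$$
iterations. The argument of Section 6 therefore shows that every $U_n$ is unbounded.

An orbit starting in $D_0$ visits every $D_n$, and it visits $\{|z|\le A+1\}$ infinitely often. In an eventually periodic Fatou component of an entire function, every orbit is bounded or tends to infinity. Hence $U$ is wandering. By normality, it is oscillating and disjoint from $I(f)$. This completes the proof of Theorem C. ∎

**Remark.** In both examples, an iterate of $f$ maps each $D_n$ into $\frac12D_{n+1}$. So hyperbolic distances between orbits starting in $D_0$ tend to zero. By [4, Theorem A], or [8, Theorem 1.1(a)], the whole wandering domain $U$ is contracting.

## 8. Proofs of Theorems A and B

**Proof of Theorem A.** For $\rho>0$, apply Theorem C with $\omega(x)=\max\{2\rho,1/\log x\}$. For $\rho=0$, take $\omega(x)=1/j$ on $[T_j,T_{j+1})$, $j\ge1$.

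In the oscillating case, $U$ is an unbounded connected set disjoint from $I(f)$. It meets the boundary of every bounded domain that it intersects. Hence $I(f)$ contains no spider's web. ∎

**Proof of Theorem B.** Suppose that the series diverges. Put $\omega(x)=\min\{2,\varepsilon(e^x)\}$ for large $x$, and $\omega=2$ on the remaining initial interval. The oscillating example of Theorem C belongs to $\mathcal G_\varepsilon$, so statements (2) and (3) of the theorem both fail.

Suppose that the series converges. Let $f\in\mathcal G_\varepsilon$, take $r_n$ and $\varepsilon_n$ as in Theorem RS, and put $x_n=\log r_n$. Since $f$ is transcendental, $x_{n+1}\ge2x_n$ for large $n$. So the indices with $\varepsilon_n\le x_n^{-1/2}$ make a finite contribution to $\sum\varepsilon_n$.

Let $n_0<n_1<\cdots$ be the remaining indices beyond a sufficiently large bound. For each such index $n$, the definition of $\varepsilon_n$ gives
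$$x_{n+2}=\log M(r_{n+1})\ge\exp\bigl(x_n^{1/2}\bigr).$$
The numbers $\mu_i=x_{n_i}^{1/4}$ therefore satisfy $\mu_i\ge T_2$ and
$$\mu_{i+2}\ge\exp(\mu_i^2/4)\ge\exp\mu_i.$$
Hence $r_{n_i}\ge\mu_i\ge T_{2+\lfloor i/2\rfloor}$. For large $i$, this gives
$$\varepsilon_{n_i}\le\varepsilon(r_{n_i})\le\varepsilon\bigl(T_{2+\lfloor i/2\rfloor}\bigr).$$
So $\sum\varepsilon_n<\infty$, and Theorem RS gives statements (2) and (3). ∎
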